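\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{Steady Navier--Stokes flows in the plane with Couette flow at infinity: existence and wake structure for arbitrary forces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We solve the stationary Navier--Stokes equations in the whole plane with the Couette flow prescribed at infinity, for every viscosity $\nu>0$ and every smooth, compactly supported force. No smallness, symmetry or moment condition is imposed. The velocity approaches the Couette flow at the rate $|z|^{-2/3}\log|z|$. The vorticity forms a two-sided wake of width $(\nu|x|)^{1/3}$, whose leading term is given by Kelvin's linear solution and depends only on the net streamwise force. We also prove existence for arbitrary forces when any other nonzero linear flow is prescribed at infinity. This answers, for linear flows, the whole-plane form of the question that Leray raised for constant ones. The proof measures the dissipation caused by the shear along the streamlines of the unknown flow, in a way that survives the inviscid limit.

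{\small\tableofcontents}

\section{Introduction}

We study the stationary problem
\begin{equation}\label{NS}
\left\{\begin{array}{l}
V\cdot\nabla V+\nabla p=\nu\Delta V+f,\qquad \nabla\cdot V=0\qquad\text{in }\R^2,\\
V(z)-V_\infty(z)\to0\qquad\text{as }|z|\to\infty,
\end{array}\right.
\end{equation}
where $z=(x,y)$, $f\in C_c^\infty(\R^2;\R^2)$, and $V_\infty(z)=Az$ with $A\neq0$ trace-free. The principal case is the Couette flow $V_\infty=(Sy,0)$. Rescaling length and velocity, we take $\nu=1$, and also $S=1$ in the Couette case. A large Reynolds number then corresponds to a force of large size and large support. The perturbation $u=V-V_\infty$ and its vorticity $\omega$ are sought as a solution of
\begin{equation}\label{vort}
\cL\omega:=V\cdot\nabla\omega-\Delta\omega=g,\qquad u=K*\omega,
\end{equation}
where $g=\partial_xf^y-\partial_yf^x$ and $K(z)=z^\perp/(2\pi|z|^2)$. A smooth solution of \eqref{vort} determines a pressure, and it solves \eqref{NS} if $u$ tends to zero.

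The condition at infinity is the classical difficulty of the plane. For constant $V_\infty$, Leray \cite{Leray} constructed flows past an obstacle with finite Dirichlet integral, but could not identify their limit. Work of Gilbarg and Weinberger \cite{GW}, Amick \cite{Amick}, and Korobkov, Pileckas and Russo \cite{KPR} shows that such flows have some limit. The prescribed one is known to be attained at small Reynolds number \cite{FS,KR}. For body forces in the whole plane, the strongest result we know is that of Guillod, Korobkov and Ren \cite{GKR}. They attain a constant $V_\infty$ if it is large compared with $f$, or if $V_\infty=0$ and $\int f=0$.

A linear flow at infinity describes a disturbance that is small compared with the scale of the ambient motion. Bretherton \cite{Breth} treated a cylinder in a Couette flow by matched asymptotics at small Reynolds number. Rigid rotation arises in the problem of a rotating body, solved for small data by Higaki, Maekawa and Nakahara \cite{HMN}. We are not aware of an existence theorem with Couette flow at infinity that allows large forces. In this case the shear feeds energy into the perturbation, so the usual energy identity does not even bound the Dirichlet integral of $u$.

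The linearization of \eqref{vort} around the Couette flow can be solved by Kelvin's method \cite{Kelvin}. With $D_t=t+t^3/12$, the kernel of $e^{t(\Delta-y\partial_x)}$ and the Green function are
\begin{equation}\label{Kelvin}
\Gamma_t(z,z')=\frac{1}{4\pi\sqrt{tD_t}}\exp\Big[-\frac{(y-y')^2}{4t}-\frac{(x-x'-t(y+y')/2)^2}{4D_t}\Big],\qquad G=\int_0^\infty\Gamma_t\,dt.
\end{equation}
The term $t^3$ expresses enhanced dissipation. In the steady problem it produces the anisotropic distance
\[
\rho(z)=1+|y|+|x|^{1/3}.
\]

\begin{proposition}[Linearized behavior]\label{prop:lin}
Let $\cW(z)=\partial_{y'}G(z,0)$ and $F=\int f\,dz$. As $|z|\to\infty$,
\[
G(z,0)=O(\rho^{-2}),\qquad \cW=O(\rho^{-3}),\qquad \int G(z,z')g(z')\,dz'=F^x\,\cW(z)+O(\rho^{-4}).
\]
Moreover $|\cW(x,0)|\approx|x|^{-1}$.
\end{proposition}

This follows from \eqref{Kelvin} and \eqref{Gder} below. The gain from $\rho^{-2}$ to $\rho^{-3}$ is a cancellation between positive and negative vorticity, and it matters for the nonlinear problem. A vorticity of size $\rho^{-2}$ induces a velocity $u^y$ of size $|x|^{-1/3}$. In the wake $|y|\approx|x|^{1/3}$, the term $u^y\partial_y$ is then as large as $y\partial_x$ and $\partial_y^2$. Thus the problem is critical at the level of estimates that ignore signs. For a large force it cannot be treated as a perturbation of the Couette flow, even far from the support of $f$.

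An obstacle of the same nature appears in the evolution problem, where the perturbation changes the shear flow that mixes it. Bedrossian, Masmoudi and Vicol \cite{BMV}, building on \cite{BM}, overcame it by working in coordinates determined by the solution. They proved enhanced dissipation in those coordinates, uniformly in the inviscid limit, and used the decay of the vorticity to control the coordinates in return. Our argument for \eqref{NS} has a similar structure. For the unforced evolution near Couette flow in the whole plane we refer to \cite{AB,LLZ,LZZ}.

\subsection{Statement of results}

\begin{theorem}\label{thm:main}
Let $V_\infty=(y,0)$. For every $f\in C_c^\infty(\R^2;\R^2)$, problem \eqref{NS} has a smooth solution with the following properties, where the constants depend only on $f$:
\begin{itemize}
\item[(i)] convergence to the Couette flow,
\begin{equation}\label{main-u}
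|V(z)-(y,0)|\lesssim\jap z^{-2/3}\log(2+|z|);
\end{equation}
\item[(ii)] decay of the vorticity at the linear rate,
\begin{equation}\label{main-om}
|\omega(z)|\lesssim\rho(z)^{-3};
\end{equation}
\item[(iii)] the linear wake at leading order: as $|z|\to\infty$,
\begin{equation}\label{main-wake}
\omega(z)=F^x\,\cW(z)+O\big(\rho(z)^{-3-1/20}\big).
\end{equation}
\end{itemize}
\end{theorem}

Up to a rigid change of coordinates, the Couette flows are the nonzero linear flows with $\det A=0$. The remaining ones are covered by the next result.

\begin{theorem}\label{thm:lin}
Let $V_\infty=Az$ with $\operatorname{tr}A=0$ and $\det A\ne0$. For every $f\in C_c^\infty(\R^2;\R^2)$, problem \eqref{NS} has a smooth solution. If $\det A>0$, then $|\omega|\lesssim\jap z^{-2}$. If $\det A<0$, then $\omega$ decays exponentially in the distance from the unstable line of $A$.
\end{theorem}

\begin{remark}
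By Proposition \ref{prop:lin}, the exponent in \eqref{main-om} is optimal whenever $F^x\neq0$. In the original units the wake has width $(\nu|x|/S)^{1/3}$. This is the steady counterpart of the enhanced dissipation time $\nu^{-1/3}$.
\end{remark}

\begin{remark}
We make no claim of uniqueness. The proof covers neither a constant $V_\infty$ nor a no-slip obstacle, and so it does not settle Leray's original problem.
\end{remark}

The proof has three main steps.
\begin{itemize}
\item We take the total stream function as the cross-stream coordinate. The resulting estimate, Proposition \ref{prop:mix}, says that high and low values of the vorticity cannot both extend across a stream tube of large flux. It needs no lower bound on the velocity and allows closed streamlines.
\item We bound $N=\sup y^2|\omega|$. This quantity controls the streamlines, and after a rescaling it plays the role of a Reynolds number. If $N$ is large, the estimate along streamlines shows that the point where it is attained cannot be connected to the force.
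\item We prove that all of the positive and negative vorticity eventually cancels. The far field then becomes perturbative, and Kelvin's kernel gives the asymptotics.
\end{itemize}
The Gevrey multipliers of \cite{BMV} are not needed; level-set arguments take their place. The use of the maximum principle on level sets of the vorticity goes back to \cite{GW,Amick}, and the zero-flux property in Lemma \ref{lem:level}(c) is a form of the Prandtl--Batchelor principle \cite{Batch}. The logarithmic test function in \S\ref{sec:flux} is Moser's \cite{Moser}; see \cite{GI} for its use in kinetic equations.

\subsection{Notation and conventions}

We write $z^\perp=(-y,x)$, $\nabla^\perp=(-\partial_y,\partial_x)$, $\jap z=(1+|z|^2)^{1/2}$ and $s^\pm=\max(\pm s,0)$. The disc of radius $R$ about the origin is $B_R$. Fix $R_0\ge1$ such that $B_*:=B_{R_0}$ contains the support of $f$, and set $\Phi=1+\norm g_1$. Note that
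\begin{equation}\label{mean}
\int g\,dz=0.
\end{equation}
Constants $C$, $c$ and those implicit in $\lesssim$ may depend on $f$, $A$ and fixed exponents. They never depend on the parameters $R$, $N$, $M$, $r$ introduced below. For $r\ge1$ we write
\begin{equation}\label{resc}
\omega_r(X,Y)=r^2\omega(r^3X,rY).
\end{equation}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{The approximate problem}

For $R>4R_0$ and any linear flow $V_\infty$, consider
\begin{equation}\label{approx}
V\cdot\nabla\omega-\Delta\omega=g\ \text{ in }B_R,\qquad\omega=0\ \text{ outside }B_R,\qquad V=V_\infty+K*\omega .
\end{equation}
Given $w\in L^4(B_R)$, the field $V_\infty+K*w$ is bounded on $B_R$ and divergence free. By Lax--Milgram, the linear problem with this drift has a unique solution $\omega\in H_0^1(B_R)$. Since $g=-\nabla\cdot f^\perp$, it satisfies
\begin{equation}\label{enst}
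\norm{\nabla\omega}_2\le\norm f_2 .
\end{equation}
The map $w\mapsto\omega$ is continuous on $L^4(B_R)$ with precompact range, so Schauder's theorem gives a solution of \eqref{approx}. By elliptic regularity, $\omega$ is smooth in $B_R$ and Lipschitz on $\R^2$.

\subsection{Coordinate transform}

Write $V_\infty=-\nabla^\perp H_\infty$ with $H_\infty$ a quadratic form; for the Couette flow $H_\infty=y^2/2$. Let $\psi$ be the logarithmic potential of $\omega$, normalized by $\psi(0)=0$, and set
\[
H=H_\infty-\psi\in C^2(\R^2),\qquad\text{so that}\qquad V=(\partial_yH,-\partial_xH).
\]
The function $H$ is analogous to the adapted coordinate of \cite{BMV}. It may have critical points, so we do not try to invert a change of variables. We use instead that $V\cdot\nabla\omega$ is the Jacobian of the map $z\mapsto(\omega,H)$. This leads to the following estimate, proved in \S\ref{sec:level}.

\begin{proposition}[Mixing along the true streamlines]\label{prop:mix}
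Let $\omega$ solve \eqref{approx}. Let $0<a<b$, $h>0$ and $\sigma\in\{-1,1\}$, and assume $|H|\le h$ on $B_*$. Suppose that some path contained in
\[
\{\omega\le a\}\cup\{\sigma H\ge2h\}
\]
joins a point of $\{\omega>b\}$ to a point of $\{|z|>R\}$. Then
\begin{equation}\label{mix}
h(b-a)\lesssim\Phi+\frac1h\int_E|V||\nabla\omega|\,dz,\qquad E=\{a<\omega<b,\ h<\sigma H<2h\}.
\end{equation}
The same statement holds with $\omega$ replaced by $-\omega$.
\end{proposition}

\subsection{Main estimates}

For the rest of \S\ref{sec:proof}, $V_\infty=(y,0)$. The first estimate, proved in \S\ref{sec:weighted}, is the a priori bound that gives existence.

\begin{proposition}[Weighted vorticity estimate]\label{prop:apriori}
Every solution of \eqref{approx} satisfies, uniformly in $R$,
\begin{equation}\label{apriori}
|\omega(z)|\lesssim\rho(z)^{-2}.
\end{equation}
\end{proposition}

The bound \eqref{apriori} is invariant at large scales under \eqref{resc}. The second estimate, proved in \S\ref{sec:flux}, shows that it is not saturated.

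\begin{proposition}[Cancellation in the far field]\label{prop:cancel}
Let $\omega$ be a smooth solution of \eqref{vort} on $\R^2$ satisfying \eqref{apriori}. Then
\begin{equation}\label{cancel}
\omega_r\to0\quad\text{locally in measure as }r\to\infty.
\end{equation}
\end{proposition}

\subsection{Conclusion of the proof}\label{sec:concl}

We use the Biot--Savart estimates of \S\ref{sec:ell} and the kernel estimates of Appendix \ref{app}.

\emph{Existence.} By \eqref{apriori} and Lemma \ref{lem:BS}, the solutions of \eqref{approx} have $\omega$ and $u$ bounded uniformly in $R$. Interior elliptic estimates give a sequence $R\to\infty$ along which $\omega$ converges in $C^\infty_{\rm loc}$. The relation $u=K*\omega$ passes to the limit by dominated convergence. The limit solves \eqref{vort} and obeys \eqref{apriori}. By Lemma \ref{lem:BS} we have $u\to0$ at infinity, so \eqref{NS} holds.

\emph{Improved decay.} Write \eqref{vort} as $y\partial_x\omega-\Delta\omega=-\nabla\cdot j$, with $j=f^\perp+u\omega$. Test this against $\Gamma_t(z,\cdot)$ and integrate over $t>0$. Since $\int\Gamma_t(z,z')\omega(z')dz'\to0$ as $t\to\infty$, we get
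\begin{equation}\label{rep}
\omega=\cG j,\qquad \cG j(z):=\int\nabla_{z'}G(z,z')\cdot j(z')\,dz',\qquad|\cG j|\lesssim\cK|j|,
\end{equation}
where $\cK$ is the positive operator defined in \eqref{Kdef}. Decompose
\[
\omega=\cG\big(f^\perp+\one_{|x|\le S_0}u\omega\big)+T\omega,\qquad Tw=\cG\big(\one_{|x|>S_0}uw\big).
\]
By Proposition \ref{prop:cancel} and Lemma \ref{lem:avg}, the function $\one_{|x|>S_0}\jap x^{1/3}\sup_y|u|$ satisfies \eqref{Lam} with $\varepsilon$ as small as we like, once $S_0$ is large. By Lemma \ref{lem:K}(ii), we may fix $S_0$ so that $T$ has norm at most $1/2$ on both $\rho^{-2}L^\infty$ and $\rho^{-9/4}L^\infty$.

The first term in the decomposition is $O(\rho^{-9/4})$, by Lemma \ref{lem:K}(i) with $(\alpha,\beta)=(5/4,2)$. Since $\omega\in\rho^{-2}L^\infty$, it is the sum of the Neumann series. This series also converges in the smaller space, so $|\omega|\lesssim\rho^{-9/4}$. Lemma \ref{lem:BS} now gives
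\[
|K|*|\omega|\lesssim\jap z^{-5/12}\log(2+|z|)\lesssim\jap x^{-2/5}.
\]
Each application of \eqref{rep} and Lemma \ref{lem:K}(i) with $\alpha=6/5$ therefore improves the decay exponent of $\omega$ by $1/5$. After three applications,
\begin{equation}\label{jdec}
|\omega|\lesssim\rho^{-57/20},\qquad|j|\lesssim\jap x^{-2/5}\rho^{-57/20},\qquad\int_{s\le\rho\le2s}|j|\,dz\lesssim s^{-1/20}\quad(s\ge1).
\end{equation}
In particular $(|K|*|\omega|)|\omega|$ is integrable. As $K$ is odd, Fubini's theorem gives $\int u\omega=0$. Hence $\int j=F^\perp=(-F^y,F^x)$.

\emph{The wake.} Let $r=\rho(z)\ge200$, and split the integral \eqref{rep} at $\rho(z')=r/200$. In the outer region $|j|\lesssim r^{-1}\jap{x'}^{-2/5}\rho(z')^{-37/20}$, which contributes $O(r^{-61/20})$ by Lemma \ref{lem:K}(i). In the inner region, \eqref{Gder} gives
\[
|\nabla_{z'}G(z,z')-\nabla_{z'}G(z,0)|\lesssim\rho(z')r^{-4},\qquad|\partial_{y'}G(z,0)|\lesssim r^{-3},\qquad|\partial_{x'}G(z,0)|\lesssim r^{-5}.
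\]
By \eqref{jdec}, this region contributes $\nabla_{z'}G(z,0)\cdot\int j+O(r^{-61/20})=F^x\cW(z)+O(r^{-61/20})$. This proves \eqref{main-wake} and \eqref{main-om}. Finally, \eqref{main-u} follows from Lemma \ref{lem:BS} with $\beta=3$. \qed

\section{Properties of the level sets}\label{sec:level}

In this section $\omega$ solves \eqref{approx} for an arbitrary linear flow. The arguments use only that $\omega$ solves a linear equation with divergence-free drift and a source of mean zero. They therefore apply equally to $-\omega$.

\subsection{Estimates independent of the drift}

\begin{lemma}\label{lem:level}
\begin{itemize}
\item[(a)] For $0\le a<b$, we have $\int_{\{a<\omega<b\}}|\nabla\omega|^2\le(b-a)\Phi$.
\item[(b)] For $b>0$, every component of $\{\omega>b\}$ meets $B_*$.
\item[(c)] For $a>0$, the unbounded component of $\{\omega<a\}$ meets $B_*$.
\item[(d)] $|\omega(z)|\lesssim(\log(2+|z|))^{-1/2}$.
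\item[(e)] If $a,d>0$ and $|\omega|\le a$ for $|y|\ge d$, then $|x|\le R_0+2\Phi d/a$ on $\{|\omega|>2a\}$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), test the equation with $\min((\omega-a)^+,b-a)$; the transport term vanishes. Part (b) is the maximum principle, since $g=0$ on a component that misses $B_*$.

For (c), let $O$ be the unbounded component and suppose that it misses $B_*$. Set $\zeta=\omega$ on $O$ and $\zeta=a$ elsewhere. Since $\omega=a$ on $\partial O$, the function $\zeta$ is Lipschitz and $\nabla\zeta=\one_O\nabla\omega$. It vanishes outside $B_R$. Also
\[
\int\zeta\,V\cdot\nabla\omega=-\int\omega\,V\cdot\nabla\zeta=-\int\zeta\,V\cdot\nabla\zeta=0 .
\]
Testing with $\zeta$ and using \eqref{mean} gives $\int|\nabla\zeta|^2=a\int g=0$. So $\zeta\equiv0$, which contradicts $\zeta=a$ on $B_*$.

For (d), let $m(r)=\max_{|z|=r}|\omega|$. By (b), $m$ is nonincreasing for $r\ge R_0$. By (c), applied to $\pm\omega$ with $a\to0$, the function $\omega$ has a zero on every circle $|z|=r>R_0$. Hence $m(r)^2\le2\pi r\int_{|z|=r}|\nabla\omega|^2$ for $R_0<r<R$. Dividing by $r$, integrating, and using \eqref{enst}, we find
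\[
m(r)^2\log(r/R_0)\le2\pi\norm f_2^2 .
\]
It remains to bound $\omega$ in $B_{2R_0}$. For $k\ge m(2R_0)$, the function $(\pm\omega-k)^+$ is supported in $\overline{B_{2R_0}}$, and
\[
\int|\nabla(\pm\omega-k)^+|^2\le\norm g_\infty\int(\pm\omega-k)^+ .
\]
Stampacchia's iteration \cite{Stamp} gives $\norm\omega_\infty\le m(2R_0)+CR_0^2\norm g_\infty$.

For (e), suppose $\omega(x_0,y_0)>2a$ with $|x_0|>R_0$. By (b), every vertical line between $x=x_0$ and $B_*$ meets $\{\omega>2a\}$. On each such line, $\omega$ falls from $2a$ to $a$ within an interval of length at most $2d$. By Cauchy--Schwarz, $\int\one_{a<\omega<2a}|\partial_y\omega|^2dy\ge a^2/(2d)$ on that line. Now integrate in $x$ and use (a).
\end{proof}

\subsection{Proof of Proposition \ref{prop:mix}}

Choose smooth nondecreasing functions $\phi_1,\phi_2:\R\to[0,1]$ that rise from $0$ to $1$ on compact intervals $I_1\subset(a,b)$ and $I_2\subset(h,2h)$, respectively. We may arrange that $|\phi_1^{(k)}|\lesssim(b-a)^{-k}$ and $|\phi_2^{(k)}|\lesssim h^{-k}$ for $k=1,2$. Set
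\[
\Xi=\big(\phi_1(\omega),\phi_2(\sigma H)\big),\qquad Z=\{\omega\in I_1,\ \sigma H\in I_2\}.
\]
The map $\Xi$ is $C^2$, and $Z$ is a compact subset of $E\subset B_R$. The complement of $Z$ is mapped into the boundary of the unit square.

Let $z_0\in\{\omega>b\}$ be the starting point of the given path. Necessarily $\sigma H(z_0)\ge2h$. We form a loop in $\R^2\setminus Z$ from four pieces.
\begin{enumerate}
\item Go from $B_*$ to $z_0$ inside $\{\omega>b\}$, by Lemma \ref{lem:level}(b). The image under $\Xi$ stays on the right side of the square and goes from $(1,0)$ to $(1,1)$.
\item Follow the given path to $\{|z|>R\}$. The image stays on the top and left sides.
\item Return to $B_*$ inside $\{\omega<a\}$, by Lemma \ref{lem:level}(c). The image stays on the left side and ends at $(0,0)$.
\item Close the loop inside $B_*$. The image stays on the bottom side.
\end{enumerate}
The image of this loop winds once around the square. Within the open set $\R^2\setminus Z$, deform the loop into a polygon in general position, and decompose that polygon into simple closed ones. The image of one of them has nonzero winding number. Let $O$ be its interior. By Stokes' theorem,
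\[
1\le\Big|\oint_{\partial O}\Xi_1\,d\Xi_2\Big|=\Big|\int_O\det D\Xi\Big|=\Big|\int_O\zeta\,V\cdot\nabla\omega\Big|,\qquad\zeta=\phi_1'(\omega)\phi_2'(\sigma H).
\]
The function $\zeta$ is supported in $Z$, which does not meet $\partial O$. Hence $\one_O\zeta$ is an admissible test function in \eqref{approx}. Using $|\nabla H|=|V|$, we obtain
\[
1\le\int|\zeta||g|+\int|\nabla\zeta||\nabla\omega|\lesssim\frac1{h(b-a)}\Big(\norm g_1+\frac1{b-a}\int_E|\nabla\omega|^2+\frac1h\int_E|V||\nabla\omega|\Big).
\]
Lemma \ref{lem:level}(a) bounds the middle term in the parentheses by $\Phi$, which proves \eqref{mix}. \qed

\section{Elliptic estimates}\label{sec:ell}

The first lemma controls the velocity and the coordinate $H$ by the weighted norm of the vorticity.

\begin{lemma}\label{lem:BS}
Let $2\le\beta\le3$ and $|w|\le\rho^{-\beta}$. Then
\begin{equation}\label{BS1}
(|K|*|w|)(z)\lesssim\jap z^{-(\beta-1)/3}\log(2+|z|).
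\end{equation}
If $w$ has compact support, its logarithmic potential $\psi$ satisfies, with a constant independent of the support,
\begin{equation}\label{BS2}
|\psi(z)-\psi(z')|\lesssim|z-z'|^{2/3}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\theta=(\beta-1)/3$, and let $n(z,s)$ be the integral of $|w|$ over the disc of radius $s$ about $z$. Since $\int|w|\,dy\lesssim\jap x^{-\theta}$, we have
\[
n(z,s)\lesssim\min(s^2,s^{1-\theta},s^{2/3}).
\]
In addition, $n(z,s)\lesssim s\jap z^{-\theta}$ for $s\le\jap z$. This follows from the previous bound unless $|z|\ge2$ and $s\le|z|/4$. In that case one of the two coordinates has size $\gtrsim|z|$ throughout the disc, which gives $n\lesssim s|z|^{-\theta}$ or $n\lesssim s^2|z|^{-\beta}$.

The left side of \eqref{BS1} is bounded by a multiple of $\sum s^{-1}n(z,s)$, summed over dyadic $s$. The ranges $s\le\jap z^{-\theta}$ and $s\ge\jap z$ contribute $O(\jap z^{-\theta})$. Each of the $O(\log(2+|z|))$ remaining terms is also $O(\jap z^{-\theta})$.

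For \eqref{BS2}, let $\delta=|z-z'|$ and integrate $\log(|z-\xi|/|z'-\xi|)$ against $w(\xi)$. Using $n\lesssim s^{2/3}$, the region $|\xi-z|\le2\delta$ contributes at most $C\sum_{s\le3\delta}s^{2/3}\log(6\delta/s)$. Its complement contributes at most $C\sum_{s\ge\delta}\delta s^{-1/3}$. Both sums are $O(\delta^{2/3})$.
\end{proof}

At the critical exponent $\beta=2$ we cannot afford the logarithm in \eqref{BS1}. It disappears after averaging in $x$.

\begin{lemma}\label{lem:avg}
Let $\omega$ be continuous with $|\omega|\lesssim\rho^{-2}$. Set $u=K*\omega$ and $\Lambda(x)=\jap x^{1/3}\sup_y|u(x,y)|$. Then
\[
\frac1S\int_{S\le|x|\le2S}\Lambda^{20}\,dx
\]
is bounded for $S\ge1$. If \eqref{cancel} holds, it tends to zero as $S\to\infty$.
\end{lemma}

\begin{proof}
For fixed $y-y'$, the components of $K$ are constant multiples of the Poisson and conjugate Poisson kernels in $x-x'$. The associated maximal operators are bounded on $L^{20}(\R)$ \cite{SW}. Apply this fact, together with Minkowski's inequality in $y'$, to the part of $\omega$ in $S/2\le|x'|\le4S$. For the rest of $\omega$, use $|K|\lesssim(S+|x'|)^{-1}$. With $r=S^{1/3}$ we obtain
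\[
\Big(\frac1S\int_{S\le|x|\le2S}\Lambda^{20}\Big)^{1/20}\lesssim\int\norm{\omega_r(\cdot,Y)}_{L^{20}(1/2\le|X|\le4)}\,dY+\iint\frac{|\omega_r|}{1+|X|}\,dX\,dY .
\]
We have $|\omega_r|\lesssim(|Y|+|X|^{1/3})^{-2}$, and the right side is finite for this majorant. The last assertion follows by dominated convergence.
\end{proof}

\section{Weighted vorticity estimate \eqref{apriori}}\label{sec:weighted}

Let $\omega$ solve \eqref{approx} with $V_\infty=(y,0)$, and set
\[
N=\max\Big\{1,\ \sup_z y^2|\omega(z)|\Big\}<\infty .
\]

\subsection{Control of the coordinate}

Apply Lemma \ref{lem:level}(e) with $d=\sqrt{N/a}$. Since $\omega$ is bounded by Lemma \ref{lem:level}(d), this gives $|\omega|\lesssim N^{1/3}|x|^{-2/3}$. Together with the definition of $N$,
\begin{equation}\label{Nbound}
|\omega(z)|\lesssim\rho\big(z/\sqrt N\big)^{-2}.
\end{equation}
It therefore suffices to bound $N$. In the variable $z/\sqrt N$ the viscosity is $1/N$, so we must exclude an inviscid limit. Rescaling Lemma \ref{lem:BS} gives
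\begin{equation}\label{coord}
\norm u_\infty\lesssim\sqrt N,\qquad|\psi(z)-\psi(z')|\lesssim\big(N|z-z'|\big)^{2/3}.
\end{equation}

Suppose that $N$ is large. Let $z_*=(x_*,y_*)$ be a point where the supremum is attained. We may assume $\omega(z_*)>0$, since every tool below applies equally to $-\omega$. Put
\[
\lambda=\omega(z_*),\qquad d=|y_*|,\qquad L=d/\lambda,\qquad\text{so that}\qquad N=\lambda d^2,\quad NL=d^3 .
\]
By Lemma \ref{lem:level}(d), $d\to\infty$ and $\lambda\to0$ as $N\to\infty$, uniformly in $R$. By \eqref{coord}, $\norm u_\infty\lesssim\sqrt\lambda\,d$. As $\partial_yH=y+u^x$, for large $N$ we have
\begin{equation}\label{mono}
\operatorname{sgn}(y)\,\partial_yH\ge d/4\qquad\text{when }|y|\ge d/2 .
\end{equation}

We now fix two small constants, independent of $N$. By \eqref{coord}, there is $\eta\in(0,1)$ such that, for large $N$,
\begin{equation}\label{window}
|\psi-\psi(z_*)|\le C(\eta+2\lambda)^{2/3}d^2\le d^2/16\quad\text{on }I\times[-d,d],\qquad I=[x_*-\eta L,x_*+\eta L].
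\end{equation}
Then set
\[
\kappa=\frac{\eta}{1024\,\Phi},\qquad h=\kappa d^2 .
\]
On $B_*$ we have $|H|\lesssim\sqrt N\lesssim d$. Hence $|H|\le h$ on $B_*$ for large $N$.

\subsection{Exclusion of crossing paths}

On $\{\omega>\lambda/16\}$, the bound \eqref{Nbound} gives $|y|\lesssim d$ and $|x|\lesssim L$, and so $|V|\lesssim d$. Let
\begin{equation}\label{levels}
\lambda/16\le a<b\le\lambda,\qquad b-a\ge\lambda/16 .
\end{equation}
By Cauchy--Schwarz and Lemma \ref{lem:level}(a),
\[
\int_{\{a<\omega<b\}}|V||\nabla\omega|\lesssim d\,(dL)^{1/2}\lambda^{1/2}=d^2 .
\]
For these levels, \eqref{mix} would give $\kappa N\lesssim1+\kappa^{-1}$. Thus, for large $N$:
\begin{equation}\label{nopath}
\text{no path as in Proposition \ref{prop:mix} exists for levels \eqref{levels} and }\sigma=\pm1.
\end{equation}

Suppose $|y|\ge d/2$ and $H(z)\ge2h$. By \eqref{mono}, the vertical ray from $z$ pointing away from the $x$-axis stays in $\{H\ge2h\}$. Applying \eqref{nopath} with $\sigma=1$, $a=\lambda/16$ and $b=\lambda/8$, we conclude that
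\begin{equation}\label{open}
\omega\le\lambda/8\qquad\text{on }\{|y|\ge d/2,\ H\ge2h\}.
\end{equation}

\subsection{Exclusion of a large eddy}

By \eqref{open}, $H(z_*)<2h$, that is, $\psi(z_*)>d^2/2-2h$. So the perturbation has displaced the streamlines near $z_*$ by a distance comparable to $d$. From \eqref{window} and $\kappa\le1/64$,
\begin{equation}\label{eye}
H\le\frac{d^2}8-\Big(\frac{d^2}2-2h-\frac{d^2}{16}\Big)<-\frac{d^2}4<-2h\qquad\text{on }I\times[-d/2,d/2].
\end{equation}
Since $|H|\le h$ on $B_*$, the interval $I$ is disjoint from $(-R_0,R_0)$. By Lemma \ref{lem:level}(b), $z_*$ is joined to $B_*$ inside $\{\omega>\lambda/2\}$. Hence every vertical line over one half of $I$ meets $\{\omega>\lambda/2\}$. That half has length $\eta L$. By Lemma \ref{lem:level}(a), one of these lines, say $x=x_1$, satisfies
\begin{equation}\label{good}
\int\one_{0<\omega<\lambda}\,|\partial_y\omega(x_1,y)|^2\,dy\le\frac{\Phi\lambda}{\eta L}=\frac{\Phi\lambda^2}{\eta d}.
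\end{equation}

Take any point of this line at which $H\ge-2h$. By \eqref{eye}, it has $|y|>d/2$. By \eqref{mono}, moving away from the axis we reach $\{H\ge2h\}$ within a distance $16\kappa d$. There $\omega\le\lambda/8$, by \eqref{open}. By \eqref{good} and Cauchy--Schwarz, the function $\min(\omega^+,\lambda)$ changes along this segment by at most
\[
(16\kappa d)^{1/2}\Big(\frac{\Phi\lambda^2}{\eta d}\Big)^{1/2}=\frac\lambda8 .
\]
So $\omega\le\lambda/4$ at the chosen point. The whole line $x=x_1$ is therefore contained in
\[
\{\omega\le\lambda/4\}\cup\{-H\ge2h\},
\]
and it contains a point of $\{\omega>\lambda/2\}$. This contradicts \eqref{nopath} with $\sigma=-1$, $a=\lambda/4$ and $b=\lambda/2$. Hence $N\lesssim1$, and \eqref{Nbound} gives \eqref{apriori}. \qed

\section{Far-field cancellation estimate \eqref{cancel}}\label{sec:flux}

Let $\omega$ be as in Proposition \ref{prop:cancel}. In the variables \eqref{resc}, the operator $r^2\cL$ becomes
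\[
\cL_r=Y\partial_X+v_r\cdot\nabla_r-\nabla_r\cdot\nabla_r,\qquad\nabla_r=(r^{-2}\partial_X,\partial_Y),\qquad v_r=r\,u(r^3X,rY),
\]
and $\nabla_r\cdot v_r=0$. Summing Lemma \ref{lem:avg} over dyadic $S\lesssim r^3$, we see that $v_r$ is bounded in $L^2_{\rm loc}(\R^2)$. The functions $\omega_r$ are bounded on compact subsets of $\R^2\setminus\{0\}$. We write $\cL^*$ and $\cL_r^*$ for the formal adjoints.

\subsection{The flux of vorticity to infinity}

Outside $\overline{B_*}$ we have $\cL\omega=0$. By Kato's inequality there is a nonnegative measure $\mu$ such that
\[
\cL\omega^+=\cL\omega^-=-\mu\qquad\text{outside }\overline{B_*}.
\]
It records the mutual cancellation of positive and negative vorticity.

Fix a smooth, compactly supported cutoff $\chi(X,Y)$ that equals $1$ on $[-1,1]^2$ and is nonincreasing in $|X|$ and in $|Y|$. Put $\chi_r(z)=\chi(x/r^3,y/r)$. For large $r$, \eqref{mean} gives $\int\omega\,\cL^*\chi_r=0$. We may therefore define, with either sign,
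\begin{equation}\label{Q}
Q(r)=\int\omega^\pm\,\cL^*\chi_r\,dz=\int\omega_r^\pm\,\cL_r^*\chi\,dX\,dY .
\end{equation}
The functions $\cL_r^*\chi$ are bounded in $L^2$ and supported in a fixed compact set away from the origin. Hence $Q$ is bounded, and $\norm{\cL^*\chi_r}_1\lesssim r^2$. For $r'>r$,
\[
Q(r)-Q(r')=\int(\chi_{r'}-\chi_r)\,d\mu\ge0 .
\]
So $Q$ has a limit at infinity, and $\epsilon_r:=\mu(\{\rho\ge r^{1/2}\})\to0$.

\subsection{The flux vanishes}

Set $\delta_r=\epsilon_r^{1/2}+r^{-1}$, $\ell_r=\log(1/\delta_r)$, and
\[
\Theta_r=\ell_r^{-1}\log\big(1+\omega_r^+/\delta_r\big).
\]
Until the end of this subsection, all bounds and limits are local on $\R^2\setminus\{0\}$. We have $0\le\Theta_r\le1+o(1)$.

The function $s^+/\delta-\log(1+s^+/\delta)$ is $C^{1,1}$, with second derivative $\one_{s>0}(s+\delta)^{-2}$. Let $\mu_r$ be the image of $\mu$ under the rescaling. The chain rule gives
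\begin{equation}\label{Theta}
\cL_r\Theta_r=\ell_r|\nabla_r\Theta_r|^2-\frac{\mu_r}{\delta_r\ell_r}.
\end{equation}
The mass of the last term tends to zero, by the choice of $\delta_r$. Testing \eqref{Theta} with a fixed cutoff shows that $\ell_r|\nabla_r\Theta_r|^2$ is bounded in $L^1$. Hence
\begin{equation}\label{gradzero}
\nabla_r\Theta_r\to0\ \text{ in }L^2,\qquad v_r\cdot\nabla_r\Theta_r\to0\ \text{ in }L^1 .
\end{equation}

Choose $0\le\varphi\in C_c^\infty((1,2))$ with integral one, and let $\vartheta_r(X)=\int\varphi(Y)\Theta_r\,dY$. Multiply \eqref{Theta} by $\varphi(Y)/Y$ and integrate in $Y$. By \eqref{gradzero}, on every bounded interval $\vartheta_r'$ is the sum of three terms:
\begin{itemize}
\item a nonnegative function;
\item a measure whose mass tends to zero;
\item the derivative of a function that tends to zero in $L^2$.
\end{itemize}
So $\vartheta_r$ is a nondecreasing function plus an error that tends to zero in $L^1$. By Helly's theorem, along a sequence $r\to\infty$ it converges in $L^1_{\rm loc}(\R)$ to a nondecreasing function $\vartheta$. Since $\partial_Y\Theta_r\to0$, it follows that $\Theta_r\to\vartheta(X)$ locally in measure.

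The same argument with $\varphi$ supported in $(-2,-1)$ shows that $\vartheta$ is nonincreasing. Hence $\vartheta$ is constant.

For each $\tau>0$ we have $\Theta_r\ge1-o(1)$ on $\{\omega_r\ge\tau\}$, while $\Theta_r=0$ on $\{\omega_r<0\}$. If $\vartheta<1$, the first fact shows that $\omega_r^+\to0$ in measure. If $\vartheta>0$, the second shows that $\omega_r^-\to0$ in measure. In either case, \eqref{Q} with the appropriate sign gives $Q(r)\to0$ along the sequence. Since $Q$ has a limit,
\begin{equation}\label{Qzero}
\lim_{r\to\infty}Q(r)=0 .
\end{equation}

\subsection{Proof of \eqref{cancel}}

Fix $\tau,\varepsilon>0$. Let $a=\tau r^{-2}$ and $B(s)=\int_a^{2a}(s-s')^+ds'$, so that $|B(s)-as^+|\le2a^2$. The function $B(\omega)$ has compact support, and outside $\overline{B_*}$ it satisfies
\[
\cL B(\omega)=-\one_{a<\omega<2a}|\nabla\omega|^2 .
\]
Testing with $1-\chi_{\varepsilon r}$ gives, for large $r$,
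\[
\int(1-\chi_{\varepsilon r})\one_{a<\omega<2a}|\nabla\omega|^2=\int B(\omega)\,\cL^*\chi_{\varepsilon r}\le aQ(\varepsilon r)+Ca^2\varepsilon^2r^2 .
\]
In the rescaled variables this implies
\[
\iint_{|X|\ge C\varepsilon^3}\one_{\tau<\omega_r<2\tau}|\partial_Y\omega_r|^2\,dX\,dY\le\tau Q(\varepsilon r)+C\tau^2\varepsilon^2 .
\]
By \eqref{apriori}, $\omega_r\le\tau$ for $|Y|\ge C\tau^{-1/2}$. Each vertical line on which $\omega_r$ exceeds $2\tau$ therefore contributes at least $c\tau^{5/2}$ to the inner integral. The set of abscissae of such lines has measure at most
\[
C\varepsilon^3+C\tau^{-5/2}\big(\tau Q(\varepsilon r)+\tau^2\varepsilon^2\big).
\]
Let $r\to\infty$, using \eqref{Qzero}, and then let $\varepsilon\to0$. This shows that $\omega_r^+\to0$ in measure. The argument for $\omega_r^-$ is identical. \qed

\section{Elliptic and hyperbolic flows: proof of Theorem \ref{thm:lin}}

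Let $\omega$ solve \eqref{approx} with $\det A\ne0$, and set $M=R_0+\norm u_\infty$. We first show that
\begin{equation}\label{major}
|\omega(Mz)|\lesssim\Upsilon(z)
\end{equation}
for a fixed function $\Upsilon\in L^{7/4}\cap L^\infty$.

\subsection{Elliptic flows}

If $\det A>0$, then $\sigma H_\infty\ge2c|z|^2$ for some sign $\sigma$ and some $c>0$. As $|\psi(z)|\le M|z|$, we have $\sigma H\ge c|z|^2$ for $|z|\ge C_0M$, provided $C_0$ is large.

Let $|z_0|=r\ge C_0M$ and $\lambda=|\omega(z_0)|>0$, and put $h=cr^2/2$. Enlarging $C_0$, we have $|H|\le h$ on $B_*$. The outward radial ray from $z_0$ lies in $\{\sigma H\ge2h\}$. Apply Proposition \ref{prop:mix} to $\pm\omega$, with $a=\lambda/4$ and $b=\lambda/2$. Here $E\subset B_r$, and $|V|\lesssim r$ on $E$. Using Lemma \ref{lem:level}(a) and (d), we obtain
\[
\lambda r^2\lesssim1+r^{-2}\cdot r\cdot r\lambda^{1/2}\lesssim1 .
\]
Since $\omega$ is bounded, \eqref{major} holds with $\Upsilon=\jap z^{-2}$.

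\subsection{Hyperbolic flows}

If $\det A<0$, rotate the axes so that $V_\infty^y=-ky$ with $k>0$. The unstable line is then $y=0$. For $|y|\ge(1+2/k)M$,
\[
\cL e^{-|y|/M}\ge\Big(\frac{k|y|-M}M-\frac1{M^2}\Big)e^{-|y|/M}\ge0 .
\]
The maximum principle and Lemma \ref{lem:level}(d) give $|\omega|\le Ce^{-|y|/M}$. Now apply Lemma \ref{lem:level}(e) with $d=M\log(C/a)$. Since $a^{-1}\log(C/a)\lesssim a^{-4/3}$, we get $|\omega|\lesssim\jap{x/M}^{-3/4}$. Interpolating between the two bounds gives \eqref{major} with $\Upsilon=\jap x^{-2/3}e^{-|y|/9}$.

\subsection{Closing the estimate}

Let $w(z)=\omega(Mz)$. By \eqref{major} and Lemma \ref{lem:level}(d),
\[
|w(z)|\lesssim\min\Big\{\Upsilon(z),\ \big(\log(2+M|z|)\big)^{-1/2}\Big\}.
\]
The right side does not depend on $R$. By dominated convergence it tends to zero in $L^{7/4}\cap L^3$ as $M\to\infty$. Since $K\in L^{7/3}+L^{3/2}$,
\[
M-R_0=\norm u_\infty\lesssim M\big(\norm w_{7/4}+\norm w_3\big)=o(M).
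\]
Thus $M$ is bounded uniformly in $R$, and we may let $R\to\infty$ as in \S\ref{sec:concl}. The limit has the stated decay. Its vorticity lies in $L^{7/4}\cap L^3$, so $u=K*\omega$ tends to zero at infinity. \qed

\appendix
\section{Estimates on Kelvin's kernel}\label{app}

Let $\tilde\Gamma_t$ be the kernel \eqref{Kelvin} with its exponent halved. Since $D_t\gtrsim t+t^3$, differentiation gives
\[
|\partial_{x'}^i\partial_{y'}^k\Gamma_t|\lesssim D_t^{-i/2}t^{-k/2}\tilde\Gamma_t,\qquad\tilde\Gamma_t\lesssim t^{-2}.
\]
Define
\begin{equation}\label{Kdef}
\tilde P_tq(z)=\int\tilde\Gamma_t(z,z')q(z')\,dz',\qquad\cK q=\int_0^\infty t^{-1/2}\tilde P_tq\,dt .
\end{equation}
As a function of $z'$, the kernel $\tilde\Gamma_t$ is a fixed multiple of a Gaussian density. Its $x'$-marginal has mean $x-ty$ and variance $\approx t+t^3$.

Throughout the appendix, $r=\rho(z)$. If $r\ge200$, then
\begin{equation}\label{dich}
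|y|\ge r/100\qquad\text{or}\qquad|y|\le r/100\ \text{ and }\ |x|\ge r^3/2 .
\end{equation}
Suppose $\rho(z')\le r/200$ and $t\le r^2$. In the first case $|y-y'|\ge r/200$. In the second case $|x-x'-t(y+y')/2|\ge r^3/4$, while $D_t\le2tr^4$. It follows that, for all $t>0$,
\begin{equation}\label{Gder}
\tilde\Gamma_t(z,z')\lesssim t^{-2}e^{-cr^2/t},\qquad|\partial_{x'}^i\partial_{y'}^kG(z,z')|\lesssim r^{-2-3i-k}\qquad\text{if }\rho(z')\le r/200 .
\end{equation}

\begin{lemma}\label{lem:K}
Let $q_{\alpha,\beta}=\jap x^{-\alpha/3}\rho^{-\beta}$.
\begin{itemize}
\item[(i)] If $1\le\alpha\le5/4$, $\beta\ge1$ and $\alpha+\beta<4$, then $\cK q_{\alpha,\beta}\lesssim\rho^{1-\alpha-\beta}$.
\item[(ii)] If $2\le\beta\le9/4$ and $\Lambda=\Lambda(x)\ge0$ satisfies
\begin{equation}\label{Lam}
\sup_{S\ge1}\frac1S\int_{|x|\le S}\Lambda^{20}\,dx\le\varepsilon^{20},
\end{equation}
then $\cK(\Lambda q_{1,\beta})\lesssim\varepsilon\rho^{-\beta}$.
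\end{itemize}
\end{lemma}

\begin{proof}
We first show that, for $0<\alpha<3$, $\beta>0$ and $\alpha+\beta<4$,
\begin{equation}\label{Pt}
\tilde P_tq_{\alpha,\beta}(z)\lesssim\begin{cases}t^{-(\alpha+\beta)/2},&t\ge r^2,\\ r^{-\alpha-\beta}+r^{-\beta}\jap{x-ty}^{-\alpha/3},&t\le r^2.\end{cases}
\end{equation}
We use two elementary facts. First, $\int_{\rho\le s}q_{\alpha,\beta}\lesssim s^{4-\alpha-\beta}$. Second, the average of $\jap{x'}^{-\alpha/3}$ against a Gaussian with mean $m$ and standard deviation $s$ is $\lesssim(\jap m+s)^{-\alpha/3}$.

For $t\ge r^2$, split the integral at $\rho(z')=\sqrt t$. Use $\tilde\Gamma_t\lesssim t^{-2}$ and the first fact inside, and the second fact outside. For $t\le r^2$, split at $\rho(z')=r/200$ and argue in the same way, using $\tilde\Gamma_t\lesssim r^{-4}$ inside, by \eqref{Gder}. This proves \eqref{Pt}.

Next we claim that, for $1\le\alpha\le5/4$,
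\begin{equation}\label{tint}
\int_0^{r^2}t^{-1/2}\Big(\frac{r^2}t\Big)^{3/40}\jap{x-ty}^{-\alpha/3}\,dt\lesssim r^{1-\alpha}.
\end{equation}
This is clear for $r\le200$. Otherwise we use \eqref{dich}. In the second case, $|x-ty|\gtrsim r^3$. In the first case, $|x-ty|\gtrsim r|t-x/y|$. By rearrangement the resulting integral is largest when $x=0$, and it converges because $\frac12+\frac3{40}+\frac5{12}<1$. Part (i) follows from \eqref{Pt} and \eqref{tint}.

For (ii), note that $|x-ty|\lesssim r^3+t^{3/2}$ and that the $x'$-marginal has standard deviation $\gtrsim t^{3/2}$. Hence \eqref{Lam} gives
\[
\tilde P_t(\Lambda^{20})\lesssim\varepsilon^{20}\big(1+r^3t^{-3/2}\big).
\]
By H\"older's inequality,
\[
\tilde P_t(\Lambda q_{1,\beta})\lesssim\varepsilon\big(1+r^2/t\big)^{3/40}\Big(\tilde P_t\big(q_{1,\beta}^{20/19}\big)\Big)^{19/20}.
\]
Since $\frac{20}{19}(1+\beta)<4$, the estimate \eqref{Pt} applies to $q_{1,\beta}^{20/19}$. It bounds the last factor by the right side of \eqref{Pt} with $\alpha=1$. Integrating against $t^{-1/2}dt$ and using \eqref{tint} completes the proof.
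\end{proof}

\end{document}
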